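\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\ls}{\lesssim}\newcommand{\lx}{\lessapprox}\newcommand{\gx}{\gtrapprox}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}\newcommand{\cI}{\mathcal I}\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Imag}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The sharp threshold for Dirac Hartree-type equations]{Scattering and non-uniqueness for Dirac Hartree-type equations: the sharp threshold for small data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
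For the three-dimensional Dirac equation with Hartree-type nonlinearity, small data scattering is known in $H^s$, $s>0$. We prove it for data with half a logarithmic derivative in $L^2$. For the Yukawa potential and every mass, this is optimal. With any smaller power of the logarithm, and in particular in the critical space $L^2$, there are arbitrarily small data with two different solutions, both limits of smooth solutions.
\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem
\begin{equation}\label{main}
(-i\partial_t+\alpha\cdot D+m\beta)\psi=(V*\la\psi,\beta\psi\ra)\beta\psi,\qquad \psi(0)=\psi_0,
\end{equation}
for $\psi:\R^{1+3}\to\C^4$. Here $D=-i\nabla$, $m\ge0$, and $\alpha_1,\alpha_2,\alpha_3,\beta$ are the Dirac matrices. The coupling constant is included in $V$, and we assume
\begin{equation}\label{growth}
|\widehat V(\xi)|\ls|\xi|^{-\gamma}\la\xi\ra^{\gamma-2}.
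\end{equation}
The Yukawa potential $e^{-|x|}/|x|$ has $\gamma=0$ and the Coulomb potential has $\gamma=2$. Both come from uncoupling the Dirac--Klein--Gordon system. For real $V$ the charge $\|\psi\|_{L^2}$ is conserved. It is also invariant under the scaling of the massless Coulomb equation, so $L^2$ is the critical space.

Herr and Tesfahun \cite{HT} obtained small data scattering in $H^s$, $s>\frac12$, for the massive Yukawa case. Using the null structure of \cite{DFS}, Yang \cite{Y} and Tesfahun \cite{T} independently reached $s>0$. Yang's theorem covers $\gamma<1$ if $m>0$, and $\gamma<2$ if $m=0$ (there in homogeneous spaces). Yang also showed that the flow is not $C^3$ for $s<0$. Cho, Hong and Lee \cite{CHL} treated the Yukawa potential in $L^2$ under additional angular regularity. These papers leave open the problem in $L^2$ itself; see also the recent account in \cite{Cho}.

We answer this question in the negative and locate the threshold. For $s,a\ge0$ let
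\[
\|f\|_{H^{s,a}}=\|\la\xi\ra^s\log^a(e+|\xi|)\widehat f\|_{L^2}.
\]

\begin{thm}[Scattering]\label{thm1}
Assume \eqref{growth}, with $0\le\gamma\le1$ if $m>0$ and $0\le\gamma<2$ if $m=0$. Let $s>0$, $a\ge0$, or let $s=0$, $a\ge\frac12$. There is $\eps_0>0$ such that every $\psi_0\in H^{s,a}$ with $\|\psi_0\|_{H^{0,1/2}}\le\eps_0$ gives a global solution $\psi\in C(\R;H^{s,a})$ of \eqref{main}, which scatters in $H^{s,a}$ as $t\to\pm\infty$. It is unique in a ball of the space $X^{0,1/2}$ of Section~\ref{sec4}, and it depends on $\psi_0$ in a locally Lipschitz way.
\end{thm}

\begin{thm}[Ill-posedness]\label{thm2}
Let $m\ge0$, $V=\pm e^{-|x|}/|x|$, $0\le a<\frac12$ and $\eps_0>0$. There is $\psi_0$ with $\|\psi_0\|_{H^{0,a}}<\eps_0$ for which \eqref{main} has two solutions $\psi^0,\psi^1\in C([0,1];H^{0,a})$ that do not agree on any interval $[0,T]$, $T>0$. Both have a bounded potential $V*\la\psi^\sigma,\beta\psi^\sigma\ra$. Both are limits in $C([0,1];H^{0,a})$ of solutions with data in $C_c^\infty$.
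\end{thm}

Thus the small data problem with Yukawa potential is well-posed in $H^{0,a}$ if and only if $a\ge\frac12$. In $L^2$ the flow map has no continuous extension to any ball about the origin. Since the potentials are bounded, the Duhamel integrals of both solutions converge absolutely in $L^2$. Other Yukawa potentials reduce to these two by scaling. We do not treat the Coulomb potential, and we do not decide whether every small $L^2$ datum has at least one scattering solution.

The logarithm comes from waves of opposite energy and almost equal frequency. They travel in opposite directions, the null structure gives no gain, and every dyadic output frequency contributes equally. For Theorem~\ref{thm1} we must avoid the further logarithm which is lost in \cite{T} when bilinear estimates are transferred to $V^2$. We therefore add to $V^2$ a norm built on the one-dimensional div--curl estimate. For that estimate see \cite{WZ}, and for its use on free Dirac waves see \cite{Li}.

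For Theorem~\ref{thm2} we use that the density $\la\psi,\beta\psi\ra$ vanishes on Majorana spinors \cite{CG,CH}. We arrange thin Majorana beams so that a perturbation runs round a closed loop, which is possible because the potential acts instantaneously. Thanks to the logarithm, the loop amplifies even when the charge is tiny. We then chain infinitely many such amplifiers, each one triggering the next at a lower frequency. Non-uniqueness through a cascade from infinite frequency appears in \cite{Ch}, and non-uniqueness through linear instability in \cite{ABC}, for other equations and by different constructions.

\subsection{Notation}
We write $\la u,v\ra=u^\dagger v$, $H=\alpha\cdot D+m\beta$, $U(t)=e^{-itH}$, $\cL=\partial_t+iH$ and $\cI F=\int_0^tU(t-s)F(s)\,ds$. It suffices to consider $t\ge0$. In Sections~\ref{sec3} and~\ref{sec4}, $P_\lambda$ is the Littlewood--Paley projection. If $m=0$, then $\lambda\in2^{\mathbb Z}$. If $m>0$, then $\lambda=1,2,4,\dots$ and $P_1=P_{\le1}$. Constants may depend on $m$.

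\section{Null structures}
Let $\la\xi\ra_m=(m^2+|\xi|^2)^{1/2}$ and $\Pi_\pm(\xi)=\frac12(1\pm(\alpha\cdot\xi+m\beta)/\la\xi\ra_m)$. From $\beta\Pi_\pm=\Pi_\mp\beta\pm m\la\xi\ra_m^{-1}$ we get
\begin{equation}\label{null}
|\Pi_\pm(\xi)\beta\Pi_\pm(\xi')|\ls(|\xi-\xi'|+m)/|\xi|\qquad\text{for }|\xi-\xi'|\le|\xi|/2 .
\end{equation}

After conjugating the standard matrices by $(\alpha_2+\beta)/\sqrt2$, we may assume that the $\alpha_j$ are real and $\beta$ is imaginary. Then $J=i\beta$ is real and antisymmetric, $J^2=-1$, and $J\alpha_j=-\alpha_jJ$. The operator $\cL=\partial_t+\cA$, with $\cA=\alpha\cdot\nabla+mJ$, is real. For $\psi=p+iq$ with $p,q$ real, \eqref{main} becomes
\begin{equation}\label{real}
\cL\psi=\phi J\psi,\qquad\phi=V*n(\psi),\qquad n(\psi)=2\,p\cdot Jq .
\end{equation}
If $V$ is real, $p$ and $q$ separately solve the same linear equation, which has propagation speed one. Complex conjugation changes the sign of $V$.

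For a unit vector $\omega$ let $E^\pm_\omega=\ker(\alpha\cdot\omega\mp1)\subset\R^4$. These planes are orthogonal and $J$ exchanges them, so $v\cdot Jv'=0$ when $v,v'$ lie in the same one. Expanding the right side below gives the following variant of the Gordon decomposition for real $Y,Q$:
\begin{multline}\label{gordon}
2\cA Y\cdot JQ=-\partial_t(Y\cdot JQ)-\sum_i\partial_i(Y\cdot J\alpha_iQ)+2mY\cdot Q\\+\cL Y\cdot JQ+Y\cdot J\cL Q .
\end{multline}

\section{Linear and bilinear estimates}\label{sec3}
\subsection{Free solutions}
Let $f$ have Fourier support in that of $P_\lambda$, and let $P_Q$ localize smoothly to a cube $Q$ of side $\mu\ls\lambda$. We use the Strichartz estimates
\begin{equation}\label{stri}
\begin{aligned}
\|U(t)P_Qf\|_{L^4_{t,x}}&\ls(\mu\lambda)^{1/4}\|P_Qf\|_{L^2}&&(m\ge0),\\
\|U(t)f\|_{L^4_tL^3_x}&\ls\lambda^{5/12}\|f\|_{L^2}&&(m>0).
\end{aligned}
\end{equation}
See \cite[Lemma 3.1]{BH} and \cite[Lemma 3.2]{Y} for the first, and \cite{MNO} for the second.

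\begin{lem}\label{transport}
For $v\in E^\pm_\omega$, $|t|\le1$, large $\lambda$ and $G=ge^{i\lambda\omega\cdot x}v$,
\[
\|U(t)G-G(\cdot\mp t\omega)\|_{L^2}\ls\lambda^{-1}\|g\|_{H^2}|v| .
\]
\end{lem}
\begin{proof}
For $\xi=\lambda\omega+\zeta$ with $|\zeta|\le\lambda/2$ we have $\Pi_\pm(\xi)v=v+O(\la\zeta\ra|v|/\lambda)$ and $\la\xi\ra_m=\omega\cdot\xi+O(\la\zeta\ra^2/\lambda)$. The remaining frequencies contribute $O(\lambda^{-2}\|g\|_{H^2}|v|)$.
\end{proof}

\subsection{Function spaces and transference}
Let $U^p$ and $V^p$ be the atomic space and the space of right-continuous functions of bounded $p$-variation on $[0,\infty)$, adapted to $U(t)$. We recall from \cite{HHK,KTV} that $U^2\subset V^2\subset U^4$, that $U(-t)u(t)$ converges as $t\to\infty$ if $u\in V^2$, and that for $F\in L^1_tL^2_x$
\begin{equation}\label{dual}
\begin{aligned}
\|\cI F\|_{U^2}&\ls\sup_{\|u\|_{V^2}\le1}\Big|\iint\la u,F\ra\Big|,\\
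\|\cI F\|_{V^2}&\ls\sup_{\|u\|_{U^2}\le1}\Big|\iint\la u,F\ra\Big| .
\end{aligned}
\end{equation}
For a unit vector $e$ write $x=se+y$ with $y\perp e$, and put $R_e[u](t,s)=\int|u|^2dy$. Let $\mathcal M_\pm$ be the convex set of locally integrable $\varrho(t,s)\ge0$, vanishing for $t<0$, such that $\partial_t\varrho+\partial_sj$ is a measure of total variation at most $1$ for some $j$ with $\frac13\varrho\le\pm j\le\varrho$. Define
\[
\|u\|_{D^\pm_e}=\inf\{c>0:\ R_e[u]\le c^2\varrho\text{ for some }\varrho\in\mathcal M_\pm\}.
\]
Since $(\sum c_k\sqrt{\varrho_k})^2\le(\sum c_k)\sum c_k\varrho_k$, this is a complete norm. It is monotone in $|u|$ and invariant under spatial translations, so convolution with an integrable kernel is bounded.

\begin{lem}\label{divcurl}
$\iint|\phi||u||v|\,dxdt\ls\|\phi\|_{L^2_{t,s}L^\infty_y}\|u\|_{D_e^+}\|v\|_{D_e^-}$.
\end{lem}
\begin{proof}
By Cauchy--Schwarz it suffices to bound $\iint\varrho_+\varrho_-$ for $\varrho_\pm\in\mathcal M_\pm$. By mollification we may assume them smooth. We have $\|\varrho_\pm(t)\|_{L^1}\le1$, so $N(t)=\iint_{s>s'}\varrho_+(t,s)\varrho_-(t,s')$ lies in $[0,1]$. Up to a term of $L^1_t$ norm at most $2$, we have $N'=\int(j_+\varrho_--\varrho_+j_-)\,ds\ge\frac23\int\varrho_+\varrho_-\,ds$.
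\end{proof}

Fix a small $c_0>0$, and then $C_0\gg(1+m)/c_0$.

\begin{lem}\label{energy}
Let $\lambda\ge m/c_0$. Let $u=\Pi_\pm u$ have Fourier support in $\{\lambda/2\le|\xi|\le2\lambda,\ \angle(\xi,e)\le30c_0\}$. Then
\[
\|u\|_{D_e^\pm}^2\ls\|u(0)\|_{L^2}^2+\|\la u,\cL u\ra\|_{L^1_{t,x}}\qquad\text{and}\qquad\|u\|_{D_e^\pm}\ls\|u\|_{U^2}.
\]
\end{lem}
\begin{proof}
Put $u'=\frac12(1\mp\alpha\cdot e)u$. The balance of charge reads
\[
\partial_tR_e[u]\pm\partial_s(R_e[u]-2R_e[u'])=2\Real\int\la u,\cL u\ra\,dy .
\]
On the Fourier support, the $i$-th derivative of $(1\mp\alpha\cdot e)\Pi_\pm(\xi)$ in the direction $e$ is $O(c_0\lambda^{-i})$ for $i=0,1,2$. Let $k(s)=\lambda\la\lambda s\ra^{-2}$. Plancherel's theorem in $y$ gives $R_e[u']\ls c_0^2\,k*R_e[u]$ and $R_e[u]\ls k*R_e[u]$. Also $k*k\ls k$. Hence $k*R_e[u]$, extended by zero to $t<0$, is a multiple of an element of $\mathcal M_\pm$, and the first bound follows. For a $U^2$ atom the source consists of the jumps, whose total variation is $O(1)$.
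\end{proof}

Let $\chi_\omega$ be a finite smooth partition of unity on $\mathbb S^2$, with $\chi_\omega$ supported within angle $c_0$ of $\omega$, acting as Fourier multipliers. For $u$ at frequency $\lambda$ set
\[
\|u\|_{X_\lambda}=\|u\|_{V^2}+\sum_{\pm,\omega}\ \sup_{\angle(e,\omega)\le10c_0}\|\chi_\omega\Pi_\pm u\|_{D_e^\pm},
\]
omitting the sum if $m>0$ and $\lambda<C_0/8$. By Lemma~\ref{energy}, $U^2\subset X_\lambda\subset V^2$. For $\phi$ at frequency $\mu$ set $\|\phi\|_\mu=\mu\|\phi\|_{L^2_{t,x}}$, except that $\|\phi\|_1=\||D|^{1/2}\phi\|_{L^2_{t,x}}$ if $m>0$. Cauchy--Schwarz in the transverse frequency gives $\|\phi\|_{L^2_{t,s}L^\infty_y}\ls\|\phi\|_\mu$. In the exceptional case we also have $\|\phi\|_{L^2_tL^3_x}\ls\|\phi\|_1$.

\begin{pro}\label{bil}
Let $\phi,u,v$ have frequencies $\mu,\lambda,\lambda'$, and let $\Theta=\min(\lambda/\lambda',\lambda'/\lambda)^{1/2}$. Then
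\begin{align}
\Big|\iint\phi\la u,\beta v\ra\Big|&\ls\Theta\|\phi\|_\mu\|u\|_{X_\lambda}\|v\|_{X_{\lambda'}},\label{b1}\\
\|P_\lambda\cI(\phi\beta v)\|_{X_\lambda}&\ls\Theta\|\phi\|_\mu\|v\|_{X_{\lambda'}}.\label{b2}
\end{align}
\end{pro}
\begin{proof}
By approximation we may assume that $\phi$ has compact support in time. In the first two cases below we prove \eqref{b1} with $V^2$ norms, and then \eqref{b2} follows from \eqref{dual}.

\emph{Case 1: $\mu\ge\max(\lambda,\lambda')/C_0$.} Use H\"older's inequality and \eqref{stri} in $L^4_{t,x}$, or in $L^4_tL^3_x$ if $m>0$ and $\mu=1$. In the remaining cases $\mu\ll\lambda\sim\lambda'$, and we split $u$ and the output, as well as $v$, by $\Pi_\pm$.

\emph{Case 2: equal signs.} Decompose $u,v$ into cubes of side $\mu$. Only cubes $Q,Q'$ at distance $O(\mu)$ interact. Freeze $\Pi_\pm$ at their centres and use \eqref{null}. This gives
\[
|\la P_Qu,\beta P_{Q'}v\ra|\ls\tfrac\mu\lambda\,(k*|P_Qu|)(k*|P_{Q'}v|),
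\]
where $k$ is a positive measure of mass $O(1)$, independent of the cubes. The square function $(\sum_Q|P_Qu|^2)^{1/2}$ obeys the bounds \eqref{stri} for free waves. These are $L^4_t$ bounds, so they pass to $U^4\supset V^2$. Summing in $Q$ by Cauchy--Schwarz, we get \eqref{b1} with constant $(\mu/\lambda)^{1/2}$, or $\lambda^{-1/6}$ if $m>0$ and $\mu=1$.

\emph{Case 3: opposite signs,} say $u=\Pi_+u$ and $v=\Pi_-v$. Only sectors at angle at most $3c_0$ interact, so \eqref{b1} follows from Lemma~\ref{divcurl}. By \eqref{dual} and $U^2\subset X_\lambda$, this gives the $V^2$ part of \eqref{b2}. Next let $F=P_\lambda\Pi_+(\phi\beta\chi_\omega v)$ and $z=\cI F$. The kernel of $P_\lambda\Pi_+$ is integrable, so Lemmas~\ref{energy} and~\ref{divcurl} give, whenever $\angle(e,\omega)\le20c_0$,
\[
\|z\|_{D_e^+}^2\ls\|\la z,F\ra\|_{L^1}\ls\|\phi\|_\mu\|z\|_{D_\omega^+}\|v\|_{X_{\lambda'}} .
\]
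The middle term is finite since $F\in L^1_tL^2_x$. Taking first $e=\omega$, and then general $e$, proves the rest of \eqref{b2}.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec4}
Put $\mathsf w_\lambda=\la\lambda\ra^s\log^a(e+\lambda)$, and let $X^{s,a}$ be the space of $\psi\in C([0,\infty);L^2)$ with
\[
\|\psi\|_{X^{s,a}}^2=\sum_\lambda\mathsf w_\lambda^2\|P_\lambda\psi\|_{X_\lambda}^2<\infty .
\]
We claim that for $\phi=V*\la\psi_1,\beta\psi_2\ra$,
\begin{equation}\label{tri}
\|\cI(\phi\beta\psi_3)\|_{X^{s,a}}\ls\sum_{i=1}^3\|\psi_i\|_{X^{s,a}}\prod_{j\ne i}\|\psi_j\|_{X^{0,1/2}} .
\end{equation}
Let $c^i_\lambda=\|P_\lambda\psi_i\|_{X_\lambda}$ and $b_\mu=\|P_\mu\phi\|_\mu$. By \eqref{b1}, duality and \eqref{growth},
\[
b_\mu\ls\min(1,\mu^{2-\gamma})\Big(\sum_{\mu\ls\lambda\sim\lambda'}c^1_\lambda c^2_{\lambda'}+\sum_{\lambda'\ll\lambda\sim\mu}\Big(\frac{\lambda'}\lambda\Big)^{1/2}(c^1_\lambda c^2_{\lambda'}+c^1_{\lambda'}c^2_\lambda)\Big).
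\]
For $m>0$ and $\mu=1$ this uses $\gamma\le1$. Since $\sum_{\mu\ls\lambda}\min(1,\mu^{2-\gamma})\ls\log(e+\lambda)$, we obtain
\begin{align*}
\|b\|_{\ell^1}&\ls\|\psi_1\|_{X^{0,1/2}}\|\psi_2\|_{X^{0,1/2}},\\
\|\mathsf wb\|_{\ell^2}&\ls\|\psi_1\|_{X^{s,a}}\|\psi_2\|_{X^{0,1/2}}+\|\psi_1\|_{X^{0,1/2}}\|\psi_2\|_{X^{s,a}} .
\end{align*}
By \eqref{b2}, $\|P_\lambda\cI(\phi\beta\psi_3)\|_{X_\lambda}$ is bounded by a multiple of
\[
\|b\|_{\ell^1}\sum_{\lambda'\sim\lambda}c^3_{\lambda'}+\|c^3\|_{\ell^\infty}\sum_{\mu\sim\lambda}b_\mu+\|b\|_{\ell^\infty}\sum_{\lambda'\gg\lambda}\Big(\frac\lambda{\lambda'}\Big)^{1/2}c^3_{\lambda'} .
\]
Multiplying by $\mathsf w_\lambda$ and summing in $\ell^2$ gives \eqref{tri}.

We also have $\|U(t)\psi_0\|_{X^{s,a}}\ls\|\psi_0\|_{H^{s,a}}$. Hence the Duhamel map is a contraction on a small ball of $X^{0,1/2}$. By \eqref{tri} the iterates also converge in $X^{s,a}$, and the limit is locally Lipschitz in the datum. Each $U(-t)P_\lambda\psi(t)$ converges as $t\to\infty$, and square summation gives scattering. \qed

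\section{Ill-posedness}
By conjugation we may take $V=e^{-|x|}/|x|$. Hardy's inequality gives
\begin{equation}\label{hardy}
\|V*(uv)\|_{W^{1,\infty}}\ls\|u\|_{H^1}\|v\|_{H^1},
\end{equation}
so \eqref{real} is locally well-posed in $H^1$, and solutions persist while their $H^1$ norm is bounded. Since $\widehat V=4\pi\la\xi\ra^{-2}$, Cauchy--Schwarz in frequency gives
\begin{equation}\label{smooth}
\|V*g\|_{H^2\cap L^\infty}\ls\|g\|_{L^2},\qquad\|V*(e^{i\zeta\cdot x}g)\|_{L^\infty}\ls\la\zeta\ra^{-2}\|g\|_{H^2}.
\end{equation}

Fix $a<\frac12$ and an integer $\ell\ge2$ with $2a<1-1/\ell$. For small $\delta$ and a large integer $K$ put
\[
L=\delta^4,\quad t_*=\delta^2,\quad\lambda=\delta^{-K},\quad M=40K,\quad\eta=\lambda^{-10},\quad\eps=\lambda^{-40M}.
\]
We write $X\lx Y$ or $X=\tO(Y)$ if $|X|\le C\delta^{-C_1}Y$, where $C_1$ is independent of $K$ and $C$ is independent of $\delta$. We write $X\approxeq Y$ if $X\lx Y\lx X$. Only finitely many exponents $C_1$ occur. We fix $K$ so that each $\delta^{-C_1}$ is at most $\lambda^{1/10}$, and then take $\delta$ small. All times lie in $[0,1]$, and $e_1,e_2,e_3$ is the standard basis.

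\subsection{The amplifier}
Take $\rho\in C_c^\infty(\R)$, positive on $(0,1)$ and zero elsewhere. For $b=1,\dots,\ell$ and an amplitude $0<\tau\le1$ define
\begin{gather*}
\omega_b=(\cos\delta^2,(-1)^b\sin\delta^2,0),\qquad\omega_b^\perp=(-\sin\delta^2,(-1)^b\cos\delta^2,0),\\
A_b(y)=\frac{\tau}{\delta L^{3/2}}\,\rho\Big(\frac{y\cdot\omega_b}L+3b\Big)\rho\Big(\frac{y\cdot\omega_b^\perp}{\delta L}-1\Big)\rho\Big(\frac{y_3}{\delta L}-2b\Big).
\end{gather*}
Let $B_b=A_b(\cdot+3L\omega_b)$, $A_b^t=A_b(\cdot-t\omega_b)$ and $B_b^t=B_b(\cdot-t\omega_b)$. We call the supports of $A_b^t$ the \emph{emitters}, with union $\cE(t)$, and those of $B_b^t$ the \emph{detectors}.

These sets are needles of length $L$ and width $\delta L$, at mutual distances at least $\delta L$. Different indices $b$ occupy disjoint slabs in the variable $x_3$. Detector $b$ follows emitter $b$ on the same line, and initially lies alongside emitter $b+1$. Even and odd needles lie on opposite sides of $\{x_2=0\}$ and drift apart.

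The potential will be governed by the positive delay operator
\[
\cK F(t)=\frac12V*\sum_bB_b^t\int_L^{2L}\big(A_b^{t-r}F(t-r)\big)(\cdot+r\omega_b)\,dr .
\]
The integrand times $B_b^t$ vanishes for $r\notin(L,2L)$. Functions are extended by zero to negative times unless stated otherwise.

Let $\chi$ be real and smooth on the ball $\mathbb B=\{|x|<3\}$, with $\chi(0)=1$ and derivatives bounded independently of $\delta$. Define $f,h_b,h_b'$ by
\begin{equation}\label{model}
\begin{gathered}
(\partial_t-\omega_b\cdot\nabla)(h_b,h_b')=\tfrac12f\,(A_b^t,B_b^t),\qquad(h_b,h_b')(0)=\chi\,(A_b,B_b),\\
f=V*\sum_bB_b^th_b .
\end{gathered}
\end{equation}
Thus $f=V*\sum_bB_b^t\,(\chi A_b)(\cdot+t\omega_b)+\cK f$, which is solved in steps of length $L$. All these functions are nonnegative. The wave $h_b'$ stays at or behind detector $b$, so $A_b^th_b'=0$. Put $S_b=\frac12fB_b^th_b$, and let $d$ be the value of $\sum_b\int_0^1\!\int S_b\,dxdt$ when $\chi\equiv1$.

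\begin{lem}\label{gain}
There are $\tau\gx1$ with $\tau^2\ls(\log\lambda)^{-1+1/\ell}$, and a nondecreasing $W\ge1$ with $W=\eta/\eps$ on $[t_*,1]$, such that the following hold.

\textup{(i)} If $F=G+\cK F$ on $[0,T]$ and $\|G(t)\|_{L^\infty}\le W(t)$, then $\|F(t)\|_{L^\infty}\lx W(t)$.

\textup{(ii)} $f\gx\eta/\eps$ on $\cE(t)$ for all $t$ in some subinterval of $[0,t_*]$ of length $2L$.

\textup{(iii)} $\eps^2d\approxeq\eta^2$. The integral of $\sum_bS_b$ over $t\le2t_*$ is $(1+O(L))d$, and its integral over $t\ge2t_*$ is $O(Ld)$.
\end{lem}

The proof is in the Appendix. We fix this $\tau$. By (i), \eqref{smooth} and induction in \eqref{model}, the functions $f,h_b,h_b'$ and their derivatives of any fixed order are $\tO(W)$ in $L^2\cap L^\infty$.

\subsection{Geometric optics}
Write $E_b^\pm=E^\pm_{\omega_b}$. The matrices $J\alpha\cdot\omega_b^\perp$ and $J\alpha_3$ are anticommuting symmetric involutions which preserve $E_b^+$. Choose a unit vector $v_b\in E_b^+$ fixed by the first, and let $v_b'=J\alpha_3v_b$. Then
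\begin{equation}\label{spin}
v_b\cdot v_b'=0,\qquad v_b\cdot J\alpha_iv_b'=-Jv_b\cdot J\alpha_iJv_b'=\delta_{i3}.
\end{equation}
With $\vartheta_b=\lambda(\omega_b\cdot x-t)$ put $\Psi^0=\sum_b\Psi_b^0$, where
\[
\Psi_b^0=A_b^t\cos\vartheta_b\,v_b+iB_b^t(\cos\vartheta_b\,v_b+\sin\vartheta_b\,v_b').
\]
Call a spinor \emph{adapted} if its real part is supported in the emitters and its imaginary part in the detectors.

We use Lax's construction \cite{Lax}. Split an amplitude as $y=y^++y^-$ according to $E_b^\pm$. The operator $\mathcal B=\cA-(\alpha\cdot\omega_b)\,\omega_b\cdot\nabla$ exchanges the two components, and $\cL(e^{i\vartheta_b}y)=e^{i\vartheta_b}G$ reads
\[
(\partial_t+\omega_b\cdot\nabla)y^+=G^+-\mathcal By^-,\qquad2i\lambda y^-=(\partial_t-\omega_b\cdot\nabla)y^-+\mathcal By^+-G^- .
\]
Start with $y^-=0$, solve the first equation with prescribed $y^+(t_0)$, update $y^-$ from the second, and repeat. Each round gains a factor $\lambda^{-1}$ in the residual and costs two derivatives, that is, a factor $\delta^{-10}$. The support in the variable $x-t\omega_b$ does not grow. We apply this to each needle and take real parts. In (G1) and (G2), the $\tO$ terms refer to the amplitudes and their derivatives.

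\textbf{(G1)} Taking $G=0$, we get an adapted $\Psi=\Psi^0+\tO(\lambda^{-1})$ with $\|\cL\Psi\|_{H^1}\le\eps\lambda^{-3}$. It satisfies $n(\Psi)=0$ and $\|\Psi\|_{L^2}+\lambda^{-1}\|\Psi\|_{H^1}\ls\tau$.

\textbf{(G2)} Let $\sigma\in\{0,1\}$, and let $\Phi_0$ be real and smooth on $[0,1]\times\mathbb B$ with
\begin{equation}\label{kink}
\Phi_0(0)=0,\qquad\partial_t\Phi_0(0)=-4\lambda^2\sigma\eps\chi,\qquad|\nabla_{t,x}^j\Phi_0|\le C_j\lambda^2\eps .
\end{equation}
Take the source $\Phi_0J\Psi$ and $y^+(0)=0$. Since $G(0)=0$, the leading term of $y^-(0)$ is $\partial_tG^-(0)/4\lambda^2$. We get an adapted $z_0$ with $\|z_0\|_{H^1}\lx\lambda^2\eps$ and
\[
\|\cL z_0-\Phi_0J\Psi\|_{H^1}\le\eps\lambda^{-3},\qquad z_0(0)=-\sigma\eps\chi J\Psi^0(0)+\tO(\eps/\lambda).
\]

\textbf{(G3)} Let $\varphi$ be real with $\|\varphi\|_{C^{50}(\mathbb B)}\le1$, and let $\widetilde\varphi=\varphi(x)(t_0-t)^{19}/19!$. Take the source $\widetilde\varphi J\Psi$ and $y^+(t_0)=0$. Each round lowers the order of vanishing at $t_0$ by at most one. After $19$ rounds we get an adapted $z$ with
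\[
z(t_0)=0,\qquad\|z\|_{L^2}\lx1,\qquad\|\cL z-\widetilde\varphi J\Psi\|_{L^2}\lx\lambda^{-19}.
\]

\subsection{The linearized equation}
The linearization of $n$ at $\Psi$ is
\[
\nu(w)=2\Real w\cdot J\Imag\Psi+2\Real\Psi\cdot J\Imag w .
\]
It vanishes when $w$ is adapted. With $\vartheta_b'=\vartheta_b+2\lambda t$ put
\[
w^*=\sum_b\Big(h_b\cos\vartheta_b'\,Jv_b+ih_b'(\cos\vartheta_b'\,Jv_b+\sin\vartheta_b'\,Jv_b')\Big).
\]

\begin{pro}\label{lin}
Let $\cL w=(V*\nu(w))J\Psi+F$ on $[0,T]$.

\textup{(i)} If $\|w(0)\|_{L^2}\le1$ and $\|F(t)\|_{L^2}\le W(t)$, then $\|w(t)\|_{L^2}\lx W(t)$.

\textup{(ii)} If $w(0)=\chi J\Psi^0(0)$ and $F=0$, then $w=w^*+\tO_{L^2}(W/\lambda)$. Moreover $V*\nu(w^*)=f\cos2\lambda t+\tO_{L^\infty}(W/\lambda)$.
\end{pro}
\begin{proof}
(i) Let $\phi=V*\nu(w)$, $X=\sup_t\|w(t)\|_{L^2}/W(t)$ and $X'=1+X/\lambda$. By \eqref{smooth}, $\|\phi\|_{H^2}\lx XW$. Since $J\Psi_b^0$ has components in $E_b^-$, Duhamel's formula and Lemma~\ref{transport} give
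\[
w(t,x)=\sum_b\int_0^t(\phi J\Psi_b^0)(t-r,x+r\omega_b)\,dr+\tO_{L^2}(X'W).
\]
Insert this in $\nu$, replacing $\Psi$ by $\Psi^0$. The slabs are disjoint, and the wave leaving a detector never meets an emitter. So only the product of the wave from emitter $b$ with detector $b$ survives. It carries the factor
\[
2\cos\vartheta_b\cos(\vartheta_b+2\lambda r)=\cos2\lambda r+\cos(2\vartheta_b+2\lambda r).
\]
By \eqref{smooth} the last term contributes $\tO(XW/\lambda^2)$ to $\phi$. With $Z=2\cK(e^{-2i\lambda t}\phi)$ we therefore have, in $L^\infty$,
\[
\phi=\Real(e^{2i\lambda t}Z)+\tO(X'W),\qquad Z=\cK Z+\cK(e^{-4i\lambda t}\overline Z)+\tO(X'W).
\]
Write the integral defining $Z$ in the variable $t-r$. Then $\partial_t$ falls only on $A_b$, $B_b$ and the spatial argument of $\phi$. Hence $\|Z\|_{H^2}+\|\partial_tZ\|_{L^2}\lx XW$. One integration by parts in $r$, followed by \eqref{smooth}, shows that $\cK(e^{-4i\lambda t}\overline Z)=\tO(XW/\lambda)$.

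Now Lemma~\ref{gain}(i) gives $\|\phi\|_{L^\infty}\lx X'W$. By Duhamel's formula $X\lx1+X/\lambda$, and so $X\lx1$.

(ii) Let $\widetilde w=U(t)w(0)+\cI(f\cos(2\lambda t)J\Psi)$. We have
\[
2\cos(2\lambda t)\,e^{i\vartheta_b}=e^{i\vartheta_b'}+e^{i\vartheta_b'-4i\lambda t}.
\]
Apply Lemma~\ref{transport}. The phase $\vartheta_b'$ is constant along the rays, so the second term is removed by one integration by parts. By \eqref{model}, $\widetilde w=w^*+\tO_{L^2}(W/\lambda)$. Next,
\[
\nu(w^*)=\sum_bB_b^th_b\big(\cos2\lambda t+\cos(2\lambda\,\omega_b\cdot x)\big)+\tO_{L^2}(W/\lambda),
\]
which by \eqref{smooth} gives the formula for $V*\nu(w^*)$. Thus $\widetilde w$ solves the linearized equation with forcing $\tO(W/\lambda)$, and (i) applies to $w-\widetilde w$.
\end{proof}

\subsection{Input and output}
The next proposition shows that an amplifier turns a very weak external potential of the form \eqref{kink} into a pair of moving dipoles. Their field will be the input of the next amplifier. Let $I$ denote integration in time from $0$.

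\begin{pro}\label{device}
Let $\sigma\in\{0,1\}$ and $T\le1$. Let $\psi\in C([0,T];H^1)$ be supported in $|x|\le2$ and solve
\[
\cL\psi=\phi J\psi,\qquad\phi=V*n(\psi)+\Phi_0+\Phi_1+\Phi_2,
\]
where the $\Phi_i$ are real, continuous in $t$ and smooth on $\mathbb B$. Assume that either $\psi(0)=\Psi(0)$ and \eqref{kink} holds, or $\psi(0)=\Psi(0)+\sigma\eps J\Psi(0)$, $\Phi_0=0$ and $\chi\equiv1$. Assume also
\begin{equation}\label{noise}
\begin{gathered}
\|\Phi_1\|_{C^{21}(\mathbb B)}\le\eps^{1/2}\lambda^{-40},\qquad\|I^{20}\Phi_1\|_{C^{21}(\mathbb B)}\le\eps\lambda^{-40},\\
\|\Phi_2\|_{C^1(\mathbb B)}\le\lambda^{-15},\qquad\Phi_2=0\ \text{ for }t\le t_* .
\end{gathered}
\end{equation}
Then $w=\psi-\Psi$ satisfies
\begin{equation}\label{state}
\|w\|_{H^1}\ls\lambda^{-7},\qquad\|w-\sigma\eps w^*\|_{L^2}\lx\eta/\lambda,\qquad\|n(\psi)\|_{L^1}\lx\eta .
\end{equation}
If $\|\varphi\|_{C^{50}(\mathbb B)}\le1$, then on $[0,T]$
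\begin{equation}\label{output}
I^{20}\Big[\int\varphi\,n(\psi)\,dx-\frac{\sigma\eps^2d}{2\lambda}\big(\partial_3\varphi(-te_1)-\partial_3\varphi(te_1)\big)\Big]=O\Big(\delta^2\frac{\eps^2d}\lambda\Big).
\end{equation}
\end{pro}
\begin{proof}
\emph{Step 1: removing the external potential.} Take $z_0$ from (G2), or $z_0=0$ under the second hypothesis. With $\cL_s=\partial_s+\cA$ put
\[
z_1(t)=\sum_{i=1}^{20}(-\cL_s)^{i-1}\big[I^i\Phi_1(t)\,J\Psi(s)\big]\Big|_{s=t}.
\]
This is adapted and $z_1(0)=0$. The sum for $\cL z_1$ telescopes to
\[
\cL z_1=\Phi_1J\Psi-\cL_s^{20}\big[I^{20}\Phi_1(t)J\Psi(s)\big]\big|_{s=t}.
\]
By \eqref{noise}, $\|z_1\|_{H^1}\le\eps^{1/2}\lambda^{-19}$ and $\|\cL z_1-\Phi_1J\Psi\|_{H^1}\le\eps\lambda^{-3}$. Let $w'=w-z_0-z_1$. Then $\nu(w)=\nu(w')$ and $n(\psi)=\nu(w')+n(w)$. Hence
\begin{gather*}
\cL w'=(V*\nu(w'))J\Psi+F,\\
F=(V*n(w)+\Phi_2)J\Psi+\phi Jw+O_{H^1}(\eps\lambda^{-3}).
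\end{gather*}
Moreover $w'(0)=\sigma\eps\chi J\Psi^0(0)+\tO_{L^2}(\eps/\lambda)$ and $\|w'(0)\|_{H^1}\lx\lambda\eps$.

\emph{Step 2: bootstrap.} Suppose $\|w'\|_{H^1}\le\lambda^2\eps W$ on an initial interval. Then $\|w\|_{H^1}$ and $\|\Phi_0+\Phi_1\|_{C^1}$ are $O(\lambda^3\eps W+\eps^{1/2}\lambda^{-19})$. Since $\eps W\le\lambda^{-10}$, their squares are $O(\lambda^{-4}\eps W)$. Also $\|\Phi_2\|_{C^1}\le\lambda^{-5}\eps W$, because $\eps W=\eta$ for $t\ge t_*$.

By \eqref{hardy}, $\|F\|_{H^1}\ls\lambda^{-2}\eps W$. Proposition~\ref{lin} gives $\|w'-\sigma\eps w^*\|_{L^2}\lx\eps W/\lambda$. Duhamel's formula in $H^1$ and \eqref{smooth} then give $\|w'\|_{H^1}\lx\lambda\eps W$, which closes the bootstrap. This proves \eqref{state}, and also
\begin{equation}\label{pot}
\phi=\sigma\eps f\cos2\lambda t+\tO_{L^\infty(\mathbb B)}(\eta/\lambda).
\end{equation}

\emph{Step 3: the linear part of the output.} The left side of \eqref{output} at time $t_0$ is computed by testing against $\widetilde\varphi$ from (G3) on $[0,t_0]$. We may take $\varphi$ real and compactly supported in $\mathbb B$. Split $w=w_1+w_2$, where
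\[
\cL w_1=\phi J\Psi-\cL\Psi,\quad w_1(0)=w(0),\qquad\cL w_2=\phi Jw,\quad w_2(0)=0 .
\]
Then $n(\psi)=\nu(w_1)+\nu(w_2)+n(w)$ and $\|w_1\|_{L^2}\lx\eta$.

Take $z$ from (G3) and differentiate $\Imag\int\la z,w_1\ra\,dx$ in time. We have $\Imag\la\widetilde\varphi J\Psi,w_1\ra=-\frac12\widetilde\varphi\,\nu(w_1)$. Also $\Imag\la z,\phi J\Psi\ra=0$, because $z$ is adapted. Therefore
\[
\iint\widetilde\varphi\,\nu(w_1)\lx\lambda^{-19}\eta+\eps\lx\eta^2\lambda^{-2}.
\]

\emph{Step 4: the quadratic part.} Call a real spinor $P$ a \emph{$\pm$ packet of size $\Lambda$} if, uniformly in $t$,
\[
P=P^0+\tO_{L^2}(\Lambda/\lambda),\qquad P^0=\sum_b\Real(e^{i\lambda\omega_b\cdot x}y_b),
\]
where $y_b$ has values in $E_b^\pm\otimes\C$, is supported in the $b$-th slab, and $\|y_b\|_{H^2}\lx\Lambda$. Suppose that $P,\cL P$ are packets of size $\Lambda$, that $Q,\cL Q$ are packets of size $\Lambda'$, and that all four have the same sign. We claim that, when tested against $\widetilde\varphi$,
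\begin{equation}\label{pack}
2P\cdot JQ=-\sum_i\partial_i(Y^0\cdot J\alpha_iQ^0)+2mY^0\cdot Q^0+\tO(\Lambda\Lambda'\lambda^{-2}),
\end{equation}
where $Y^0=\pm\lambda^{-1}\sum_b\Imag(e^{i\lambda\omega_b\cdot x}y_b)$.

To see this, let $P^{\rm lo}$ be a smooth truncation of $P$ to $|\xi|\le\lambda/2$, equal to $P$ on $|\xi|\le\lambda/4$. Both $P^{\rm lo}$ and the part of $\varphi Q$ in $|\xi|\le\lambda/2$ are smaller than the packets by a factor $\tO(\lambda^{-1})$. So $P^{\rm lo}$ contributes to the error only. Apply \eqref{gordon} to $Y=\cA^{-1}(P-P^{\rm lo})$. We have $Y=Y^0+\tO_{L^2}(\Lambda\lambda^{-2})$, and $\cL Y$ has an expansion of the same form. The leading parts of $Y\cdot JQ$, $\cL Y\cdot JQ$ and $Y\cdot J\cL Q$ vanish, since $E_b^\pm\perp JE_b^\pm$. This proves \eqref{pack}.

By \eqref{state} and \eqref{pot}, the real and imaginary parts of $w$ and $\cL w$ are $-$ packets of size $\eta$. Those of $\Psi$ and $\cL\Psi$ are $+$ packets of size $1$. Further,
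\[
\cL w_2=\sigma\eps^2f\cos(2\lambda t)Jw^*+\tO_{L^2}(\eta^2/\lambda).
\]
As in Proposition~\ref{lin}(ii), it follows that
\[
w_2=-\sigma\eps^2\sum_b\Big(g_b\cos\vartheta_b\,v_b+ig_b'(\cos\vartheta_b\,v_b+\sin\vartheta_b\,v_b')\Big)+\tO_{L^2}(\eta^2/\lambda),
\]
where $(\partial_t+\omega_b\cdot\nabla)(g_b,g_b')=\frac12f\,(h_b,h_b')$ with zero data. So $w_2$ and $\cL w_2$ consist of $+$ packets of size $\eta^2$. Note that $A_b^tg_b'=0$.

Apply \eqref{pack} to $n(w)$ and to the two terms of $\nu(w_2)$. Terms containing $e^{\pm2i\lambda\omega_b\cdot x}$ gain another factor $\lambda^{-1}$ on integration by parts. By \eqref{spin}, the mass terms and the terms with $i=1,2$ have no other part. Together with Step 3 this gives, when tested against $\widetilde\varphi$,
\[
n(\psi)=\frac{\sigma\eps^2}{2\lambda}\,\partial_3\sum_b(\varrho_b^+-\varrho_b^-)+\tO(\eta^2\lambda^{-2}),\qquad\varrho_b^+=g_bB_b^t,\quad\varrho_b^-=h_bh_b' .
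\]
By \eqref{model}, $(\partial_t\pm\omega_b\cdot\nabla)\varrho_b^\pm=S_b$ and $\varrho_b^\pm(0)=0$. For $t\le2t_*$ the source $S_b\ge0$ is supported in $|x|\ls\delta^2$. Also $|\omega_b-e_1|\le\delta^2$. Lemma~\ref{gain}(iii) therefore gives
\[
\sum_b\int\partial_3\varphi\,(\varrho_b^--\varrho_b^+)\,dx=d\,\big(\partial_3\varphi(-te_1)-\partial_3\varphi(te_1)\big)+O(\delta^2d).
\]
(For $t\le2t_*$ both sides are $O(\delta^2d)$.) Since $\eta^2\lx\eps^2d$, we obtain \eqref{output}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Take $\lambda_1$ large and $\lambda_{j+1}=\lambda_j^M$. A subscript $j$ marks the objects built above with $\lambda=\lambda_j$. In particular $\eps_j=\lambda_{j+1}^{-40}$ and $\delta_{j+1}=\lambda_j^{-40}$. By (G1),
\begin{equation}\label{small}
\sum_j\sup_t\|\Psi_j(t)\|_{H^{0,a}}\ls\sum_j\tau_j(\log\lambda_j)^a\ls\sum_j(\log\lambda_j)^{a-\frac12+\frac1{2\ell}},
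\end{equation}
and this is less than $\eps_0$ if $\lambda_1$ is large.

\emph{Placing the amplifiers.} Let $x_1=0$ and $x_{j+1}=x_j+D_{j+1}(e_1+e_3)/\sqrt2$. Along this line $\partial_1\partial_3V=\frac12(V''-V'/|x|)$, which is positive and comparable to $V$ for $|x|\ge1$. We can therefore choose $D_{j+1}$ so that
\begin{equation}\label{calib}
\frac{\eps_{j+1}^2d_{j+1}}{\lambda_{j+1}}\,\partial_1\partial_3V(x_j-x_{j+1})=4\lambda_j^2\eps_j .
\end{equation}
By Lemma~\ref{gain}(iii), $V(D_{j+1})\le\lambda_{j+1}^{-18}$. In particular $D_{j+1}\ge10$. At distance $D+O(1)$, every derivative of $V$ is $O(V(D))$. Define
\[
\psi_0=\sum_{j\ge1}\Psi_j(0,\cdot-x_j).
\]

\emph{Finite chains.} For $N\ge1$ and $\sigma\in\{0,1\}$, let $\psi^{N,\sigma}$ be the $H^1$ solution with the $C_c^\infty$ datum
\[
\sum_{j\le N}\Psi_j(0,\cdot-x_j)+\sigma\eps_NJ\Psi_N(0,\cdot-x_N).
\]
Consider an interval of existence $[0,T]$, $T\le1$. By finite speed of propagation, $\psi^{N,\sigma}=\sum_{j\le N}\psi_j(t,\cdot-x_j)$ with $\psi_j$ supported in $|x|\le2$. Each $\psi_j$ conserves its charge. It solves the equation in the external potential $\sum_{i\ne j}\Phi^{(i)}$, where
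\[
\Phi^{(i)}(t,y)=(V*n(\psi_i))(t,y+x_j-x_i).
\]
We check by downward induction on $j$ that Proposition~\ref{device} applies to $\psi_j$.

Put $\Phi_2=\sum_{i<j}\Phi^{(i)}$. By conservation of charge, $\|\Phi_2\|_{C^1(\mathbb B)}\ls V(D_j)\le\lambda_j^{-18}$. The real and imaginary parts of $\psi_i(0)$ have supports at distance at least $\delta_i^5$. So $n(\psi_i)=0$ for $t<\delta_i^5/2$, whatever the potential is. Hence $\Phi_2=0$ for $t\le\delta_j^2$. This settles the case $j=N$, with $\Phi_0=\Phi_1=0$.

For $j<N$, write $\widetilde y=y+x_j-x_{j+1}$ and put
\begin{gather*}
\Phi_0(t,y)=\frac{\sigma\eps_{j+1}^2d_{j+1}}{2\lambda_{j+1}}\big(\partial_3V(\widetilde y-te_1)-\partial_3V(\widetilde y+te_1)\big),\\
\Phi_1=\sum_{i>j}\Phi^{(i)}-\Phi_0 .
\end{gather*}
By \eqref{calib}, condition \eqref{kink} holds with $\chi(y)=\partial_1\partial_3V(\widetilde y)/\partial_1\partial_3V(x_j-x_{j+1})$. The terms with $i\ge j+2$ are $O(\lambda_{j+2}^{-18})$ in $C^{21}(\mathbb B)$. By \eqref{state} for $\psi_{j+1}$,
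\[
\|\Phi_1\|_{C^{21}(\mathbb B)}\ls\lambda_{j+1}^{-27}\ll\eps_j^{1/2}\lambda_j^{-40}.
\]
Apply \eqref{output} for $\psi_{j+1}$ to $\varphi=V(\widetilde y-\cdot)$ and its derivatives. With \eqref{calib} this gives
\[
\|I^{20}\Phi_1\|_{C^{21}(\mathbb B)}\ls\delta_{j+1}^2\lambda_j^2\eps_j+\lambda_{j+2}^{-18}\ll\eps_j\lambda_j^{-40}.
\]
So \eqref{noise} holds, and the induction is complete. The resulting bounds \eqref{state} show that $\psi^{N,\sigma}$ exists on $[0,1]$.

\emph{Passing to the limit.} By \eqref{state} and \eqref{hardy}, the potentials of $\psi^{N,\sigma}$ are bounded uniformly in $N$. For fixed $j$, the pieces $\psi_j$ have a fixed compact support and are bounded in $C_tH^1\cap C^1_tL^2$. Along a subsequence they converge in $C_tH^{1/2}$ for every $j$. By \eqref{small} and $\|\psi_j-\Psi_j\|_{H^1}\ls\lambda_j^{-7}$, the sums $\psi^{N,\sigma}$ then converge in $C([0,1];H^{0,a})$ to some $\psi^\sigma$. Its potential is bounded and $\psi^\sigma(0)=\psi_0$. The potentials converge in $L^1$ and are uniformly bounded, so $\psi^\sigma$ solves \eqref{main}.

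Finally, \eqref{state} passes to the limit. By Lemma~\ref{gain}(ii), Proposition~\ref{lin}(ii) and \eqref{smooth}, we have $\eps_j\|w_j^*(t)\|_{L^2}\gx\eta_j$ at some time $t\le\delta_j^2$. The error in \eqref{state} is only $\tO(\eta_j/\lambda_j)$. Thus $\psi^1(t)\ne\psi^0(t)$ at that time. Since $\delta_j\to0$, the theorem follows. \qed

\section{Appendix}
\begin{proof}[Proof of Lemma~\ref{gain}]
The operator $\cK$ uses only the values of $F$ on the emitters, and $\|\cK1\|_{L^\infty(\R^3)}\lx\tau^2$. So it suffices to work on $\cE(t)$. For $s\ge0$, let $u_s=1$ for $t\le s$ and $u_s=\cK u_s$ for $t>s$. Put
\[
\mu_s(t)=\sup_{\cE(t)}u_s(t),\qquad W(t)=\sup_{t'\le t}\mu_0(t').
\]
In coordinates moving with the needles, the kernel of $\cK$ is nonincreasing in time. Indeed, $V$ is radially decreasing, and no distance between points of the needles decreases. Hence
\begin{equation}\label{mono}
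\mu_s(t)\le\mu_{s'}(t-s+s')\qquad(0\le s'\le s\le t).
\end{equation}

\emph{Step 1: choice of $\tau$.} The density convolved with $V$ in $\cK1$ has mass $O(\tau^2L)$. For $t\ge t_*$, every emitter is at distance $\gtrsim L$ from every detector. So $\cK1\ls\tau^2$ on $\cE(t)$. For small $\tau$ it follows that $W$ is constant on $[t_*,1]$, and that
\begin{equation}\label{decay}
\mu_0(t)\le2^{-1/(4\delta^2)}W(1)\qquad(t\ge2t_*-2L).
\end{equation}

Now let $t\le L/\delta$, so that the relative drift of the needles is $O(\delta L)$. Let $\cE_b'(t)$ be the middle half, lengthwise, of emitter $b$. Suppose that $F\ge0$, and that $F\ge1$ on $\cE_b'$ during $[t-2L,t]$. Then the density on detector $b$ has mass $\gtrsim\tau^2$ per unit length along its middle three quarters. Hence $\cK F\ge c\tau^2$ on $\cE(t)$. If $b<\ell$, then $\cE'_{b+1}(t)$ lies alongside this part of the detector, at distance $O(\delta L)$. There we get
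\[
\cK F\gtrsim\tau^2\int_0^{L/16}\frac{ds}{s+C\delta L},\qquad\text{so}\qquad\cK F\ge c\tau^2\log(1/\delta).
\]
Choose $\tau=\tau_1$ with $(c\tau_1^2/2)^\ell\log^{\ell-1}(1/\delta)=1$. Take weights $k_{b+1}=\frac c2\tau_1^2\log(1/\delta)k_b$ with $\max_bk_b=1$. Then $2^{t/2L}\sum_bk_b\mathbf 1_{\cE_b'(t)}$ is a subsolution for $t\le L/\delta$, and it is at most $1$ for $t\le0$. Thus $W(1)\ge2^{1/(2\delta)}>\eta/\eps$.

On the other hand, $W\equiv1$ when $\tau$ is a suitable fixed power of $\delta$. Since $u_0$ is a polynomial in $\tau^2$ with bounded coefficients, $W(1)$ is continuous in $\tau$. So we can choose $1\lx\tau\le\tau_1$ with $W(1)=\eta/\eps$.

\emph{Step 2: a Harnack inequality.} Between emitters and detectors, $V\approxeq1$. So if $F$ is $u_0$ or $f$, then $F\approxeq\mu(t):=\sup_{\cE(t)}F$ on $\cE(t)$. At times when $F=\cK F$,
\[
\mu(t)\approxeq\int\kappa(r)\mu(t-Lr)\,dr,\qquad\kappa(r)=\int\rho(\zeta)\rho(\zeta+2r-3)\,d\zeta .
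\]
The function $\kappa$ is bounded, and is positive exactly on $(1,2)$. For $s\ge13L$ we claim that
\begin{equation}\label{harnack}
\mu(t)\approxeq\int_{s-12L}^{s-10L}\mu\qquad\text{for all }t\in[s-2L,s].
\end{equation}
For the upper bound, iterate the relation until the time falls in the range of integration. This takes at most ten steps. For the lower bound, iterate seven times and use that $\kappa^{*7}\gtrsim1$ on $[8,12]$.

For $t\le13L$, iteration gives $u_0\approxeq1$ and $f\lx1$. Consequently, for every $s\ge0$,
\begin{equation}\label{window}
u_0\approxeq\mu_0(s)\quad\text{on }\cE(t),\ t\in[s-2L,s].
\end{equation}
The source term of $f$ is $\gx\kappa(t/L)$ on $\cE(t)$. So \eqref{harnack} gives $f\approxeq1$ for $t\in[11L,13L]$. By comparison, $f\approxeq u_0$ on $\cE(t)$ for all $t\ge11L$.

\emph{Step 3: conclusion.} Given $s\le t$, choose $0\le s'\le s$ with $\mu_0(s')\ge W(s)/2$. By \eqref{window} and comparison, $u_0\gx W(s)u_{s'}$ after time $s'$. With \eqref{mono} we get
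\[
\mu_s(t)\lx W(t)/W(s).
\]
To prove (i), split $G$ into $O(1/L)$ pieces supported in time intervals $[s-L,s)$. The delay in $\cK$ is at least $L$. So the solution generated by one piece equals that piece up to time $s$, and afterwards its modulus is at most $W(s)u_s\lx W(t)$. Summing gives (i).

Statement (ii) follows from \eqref{window}, with $s\le t_*$ chosen so that $\mu_0(s)\ge W(1)/2$.

For (iii), put $n^*=\sum_bB_b^th_b\ge0$. We have $f\approxeq\int n^*dx$ on the emitters and $f\gtrsim\int n^*dx$ on the detectors. Hence $\sum_b\int S_b\,dx\gx(\sup_{\cE(t)}f)^2$, and (ii) gives $d\gx W(1)^2$. Conversely,
\[
\sum_b\int S_b\,dx\lx\sup_{[t-2L,t]}\mu_0^2 .
\]
This gives $d\lx W(1)^2$, and by \eqref{decay} it gives the bound for $t\ge2t_*$. Finally, $\chi=1+O(L)$ on the initial emitters. By positivity, replacing $1$ by $\chi$ changes $f$ and $h_b$ by factors $1+O(L)$. This proves the remaining assertion.
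\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. \textbf{196} (2022), 415--455.
\bibitem{BH} I. Bejenaru and S. Herr, \emph{On global well-posedness and scattering for the massive Dirac--Klein--Gordon system}, J. Eur. Math. Soc. \textbf{19} (2017), 2445--2467.
\bibitem{CH} T. Candy and S. Herr, \emph{On the Majorana condition for nonlinear Dirac systems}, arXiv:1709.09568.
\bibitem{CG} J. M. Chadam and R. T. Glassey, \emph{On certain global solutions of the Cauchy problem for the (classical) coupled Klein--Gordon--Dirac equations in one and three space dimensions}, Arch. Rational Mech. Anal. \textbf{54} (1974), 223--237.
\bibitem{Cho} Y. Cho, \emph{Scattering for cubic and Yukawa--Hartree Dirac equations with polynomially decaying spacetime metrics}, arXiv:2611.17593.
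\bibitem{CHL} Y. Cho, S. Hong and K. Lee, \emph{Scattering and non-scattering of the Hartree-type nonlinear Dirac system at critical regularity}, arXiv:2106.01633.
\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.
\bibitem{DFS} P. D'Ancona, D. Foschi and S. Selberg, \emph{Null structure and almost optimal local regularity for the Dirac--Klein--Gordon system}, J. Eur. Math. Soc. \textbf{9} (2007), 877--899.
\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941; erratum \textbf{27} (2010), 971--972.
\bibitem{HT} S. Herr and A. Tesfahun, \emph{Small data scattering for semi-relativistic equations with Hartree type nonlinearity}, J. Differential Equations \textbf{259} (2015), 5510--5532.
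\bibitem{KTV} H. Koch, D. Tataru and M. Vi\c{s}an, \emph{Dispersive equations and nonlinear waves}, Birkh\"auser, Basel, 2014.
\bibitem{Lax} P. D. Lax, \emph{Asymptotic solutions of oscillatory initial value problems}, Duke Math. J. \textbf{24} (1957), 627--646.
\bibitem{Li} J.-Y. Li, \emph{Spinorial div-curl structure and bilinear null-form estimates for Dirac equations}, arXiv:2608.00477.
\bibitem{MNO} S. Machihara, K. Nakanishi and T. Ozawa, \emph{Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation}, Rev. Mat. Iberoamericana \textbf{19} (2003), 179--194.
\bibitem{T} A. Tesfahun, \emph{Small data scattering for a cubic Dirac equation with Hartree type nonlinearity in $\R^{1+3}$}, arXiv:1710.07919.
\bibitem{WZ} S. Wang and Y. Zhou, \emph{Physical space approach to wave equation bilinear estimates revisit}, Ann. PDE \textbf{10} (2024).
\bibitem{Y} C. Yang, \emph{Scattering results for Dirac Hartree-type equations with small initial data}, arXiv:1710.11524.
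\end{thebibliography}
\end{document}
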